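\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\LB}{{\mathcal L}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Def}{{\rm Def}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\contr}{\mathbin{\lrcorner}}

\begin{document}
\title[Crepant resolutions and Weyl groups]
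{Simultaneous crepant resolutions and Weyl groups in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi:X\rightarrow Y$ be a projective crepant resolution of a projective
variety. We prove that two deformations of $X$ which blow down to the same
deformation of $Y$, over a smooth base, differ by a sequence of reflections
in exceptional divisors (Theorem \ref{thm-A}). If $X$ is unobstructed and $Y$
has no vector fields, it follows that $\Def(X)\rightarrow\Def(Y)$ is a Galois
cover of the normalization of its image, and that the Galois group is a Weyl
group (Theorem \ref{thm-B}). This extends the Galois cover of Burns and Wahl
from surfaces to all dimensions, with no further condition on the singularities.

We then determine the group when $X$ has trivial canonical bundle
(Theorem \ref{thm-C}). It can be non-trivial even when $Y$ is a threefold
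with one isolated singular point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $Y$ be a normal complex projective variety of dimension $n$ with
canonical singularities. A {\em crepant resolution} of $Y$ is a birational
morphism $\pi:X\rightarrow Y$ from a smooth projective variety, such that
$K_X=\pi^*K_Y$. Every deformation of $X$ blows down to a deformation of $Y$
\cite[Proposition 11.4]{KM1}. We get a morphism of Kuranishi spaces
\[
f \ : \ \Def(X) \ \longrightarrow \ \Def(Y).
\]
When $n=2$, the singularities of $Y$ are rational double points, and $f$ is
the quotient by the product of their Weyl groups. This is the theorem of Burns
and Wahl \cite{BW}, which rests on Brieskorn's simultaneous resolution
\cite{Br}. In higher dimensions the structure of $f$ has been determined for
symplectic varieties and for some Calabi--Yau threefolds (see section
\ref{sec-earlier}). We address the general problem: {\em which deformations of
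$X$ have the same blow-down, and what group relates them?}

\subsection{A simultaneous resolution is unique up to reflections}
Deformations are taken in the analytic category, as germs along the central
fiber, and need not be projective. Let $T$ be a smooth germ and
$\Y\rightarrow T$ a deformation of $Y$.

\begin{defi}
A {\em simultaneous resolution} of $\Y$ is a deformation $\X\rightarrow T$ of
$X$, with a $T$-morphism $\Pi:\X\rightarrow\Y$ extending $\pi$. A prime
$\pi$-exceptional divisor $E\subset X$ {\em survives} in $\X$, if some
effective divisor of $\X$ intersects $X$ set-theoretically along $E$.
\end{defi}

\begin{defi}
A {\em contraction} $\alpha$ of $E$ is a sequence of flops
$X\dashrightarrow X_1$ over $Y$, followed by an extremal divisorial contraction
$\varphi:X_1\rightarrow Z$ over $Y$, whose exceptional divisor $G$ is the
strict transform of $E$. Identify $\NS(X)_\QQ$ with $\NS(X_1)_\QQ$, choose a
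curve $C$ contracted by $\varphi$, and set
\[
s_\alpha(D) \ := \ D-2\,\frac{D\cdot C}{G\cdot C}\,E, \qquad D\in\NS(X)_\QQ.
\]
\end{defi}

Every prime $\pi$-exceptional divisor has a contraction. Two simultaneous
resolutions $\X$ and $\X'$ of $\Y$ are isomorphic in codimension one, and the
strict transform defines an automorphism $\theta(\X,\X')$ of $\NS(X)$
(section \ref{sec-theta}).

\begin{thm}\label{thm-A}
Let $\X$ be a simultaneous resolution of $\Y$.
\begin{enumerate}
\item\label{A1}
Let $\alpha$ be a contraction of a divisor which does not survive in $\X$.
There is a unique simultaneous resolution $\sigma_\alpha\X$ of $\Y$ satisfying
$\theta(\X,\sigma_\alpha\X)=s_\alpha$.
\item\label{A2}
Every simultaneous resolution of $\Y$ is obtained from $\X$ by a finite
sequence of the operations in part \ref{A1}.
\end{enumerate}
\end{thm}

\subsection{The blow-down map is a Galois cover}
Assume now that $H^0(Y,T_Y)=0$. This holds, for example, if $Y$ is of general
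type. Then $H^0(X,T_X)=0$ as well, and both Kuranishi families are universal.
Let $R$ be the set of prime $\pi$-exceptional divisors which do not survive in
the Kuranishi family of $X$.

\begin{thm}\label{thm-B}
The morphism $f$ is finite. Assume in addition that $\Def(X)$ is smooth.
\begin{enumerate}
\item\label{B1}
For $E\in R$, the reflection $s_E:=s_\alpha$ does not depend on the
contraction $\alpha$ of $E$. The $s_E$ are the simple reflections of a finite
Weyl group $W\subset GL(\NS(X)_\QQ)$.
\item\label{B2}
$W$ acts faithfully on $\Def(X)$, and the fibers of $f$ are the $W$-orbits.
In particular, $\Def(X)/W$ is the normalization of the image of $f$.
\end{enumerate}
\end{thm}

When $X$ is obstructed, Theorem \ref{thm-A} still describes the arcs in
$\Def(X)$ having a given image. We do not construct a group action on the
possibly non-reduced space $\Def(X)$ in that case.

\subsection{The Galois group in the Calabi--Yau case}
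Assume that $K_X$ is trivial and $H^1(X,\OO_X)=0$. Then $\Def(X)$ is smooth,
by the Bogomolov--Tian--Todorov theorem. A vector field on $Y$ is a reflexive
$(n-1)$-form, so it extends to $X$ \cite{GKKP}, where
$h^{n-1,0}=h^{0,1}=0$. Hence Theorem \ref{thm-B} applies.

Given a contraction $\alpha$ of $E$, set $B:=\varphi(G)$. Let $g(\alpha)$ be
the geometric genus of a resolution of $B$ if $\dim B=n-2$, and $0$ otherwise.

\begin{thm}\label{thm-C}
$E$ belongs to $R$, if and only if $g(\alpha)>0$. In that case the
$(-1)$-eigenspace of $s_E$ in the tangent space $H^1(X,T_X)$ of $\Def(X)$ has
dimension $g(\alpha)$.
\end{thm}

For example, $f$ is injective if no exceptional divisor has a resolution
carrying a non-zero holomorphic $(n-2)$-form.

\subsection{Earlier work}\label{sec-earlier}
For a symplectic resolution, Namikawa proved that $f$ is finite and surjective
\cite{Na1}. Markman proved that it is Galois, with group the product of Weyl
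groups attached to the codimension two strata of the singular locus
\cite{Ma1} (see also \cite{Na2}). For a Calabi--Yau threefold with a curve of
$ADE$ singularities, see \cite{Sz} and \cite{Ma1}. Deformations of crepant
resolutions of other threefold singularities, and of isolated singularities in
general, are studied in \cite{Gr} and \cite{FL}. In the cases where the Galois
group was known, it is read off from the codimension two strata of $Y$. The
example in section \ref{sec-example} shows that no such description holds in
general.

Three ideas in the proof come from earlier work. A reflection is realized by
a flop of the total space in \cite{BR} for surfaces, and in \cite{Wi} for
Calabi--Yau threefolds; see \cite{Lu1,Lu2} for the resulting Weyl groups of
threefolds. Flopping first, in order to attach a reflection to a divisor which
is not itself contractible, is the method of \cite{Ma2} in the symplectic case,
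where it relies on \cite{Dr}. The criterion in Theorem \ref{thm-C} extends
Wilson's criterion for ruled surfaces \cite{Wi}.

\subsection{The structure of the paper}
Section \ref{sec-example} contains the example. In section \ref{sec-flops} we
deform flops and divisorial contractions. In section \ref{sec-reflection} we
construct $\sigma_\alpha\X$. Theorem \ref{thm-A} is completed in section
\ref{sec-comparison}. Theorem \ref{thm-B} is proven in section
\ref{sec-galois} and Theorem \ref{thm-C} in section \ref{sec-CY}.

\section{An example with an isolated singularity}\label{sec-example}
Let $x,y,z,w,v$ be coordinates on $\PP^4$ and set $I:=(x,y,z)$. Let $Y$ be a
general quintic of the form
\[
v^2c(x,y,z)+v\,f_4(x,y,z,w)+f_5(x,y,z,w)=0, \qquad f_4\in I^2,\ \ f_5\in I,
\]
where $c$ is a cubic. The base locus of this linear system is the line
$x=y=z=0$. The polynomial $f_5$ contains a term $w^4l(x,y,z)$, with $l$ linear,
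so $Y$ is smooth along this line where $w\neq0$. By Bertini's theorem, the only
singular point of $Y$ is $p=(0:0:0:0:1)$.

Give $x,y,z,w$ the weights $2,2,2,1$. The leading term of the equation at $p$
is $c+w^2q+w^4l$, with $q$ a quadric in $x,y,z$, and has weight $6$. It is a
smooth cubic form in $x,y,z,w^2$. The weighted blow-up $Z\rightarrow Y$ is
crepant, since $2+2+2+1-1-6=0$, and its exceptional divisor is a cubic surface.
$Z$ has transversal $A_1$ singularities along the elliptic curve $w=c=0$ of
that surface, and is smooth elsewhere.

Blowing up the curve gives a crepant resolution $X$ with two exceptional
divisors. One is rational, so all its contractions have $g=0$. The other is
contracted onto the elliptic curve by $X\rightarrow Z$, so $g=1$. By Theorems
\ref{thm-B} and \ref{thm-C}, $W=\ZZ/2\ZZ$, and $f$ has degree two onto its
image.

\section{Deformations of crepant contractions}\label{sec-flops}
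A {\em model} is a normal projective variety with a crepant birational
morphism to $Y$. Models have canonical, hence rational, singularities. A model
is {\em minimal}, if it is $\QQ$-factorial and terminal. All minimal models are
isomorphic to $X$ in codimension one. We use the following results.

\begin{enumerate}
\item[(a)]
Let $\varphi:V\rightarrow Z$ be a morphism of models over $Y$. A deformation
$\V$ of $V$ determines a deformation $\Z$ of $Z$ and a morphism
$\Phi:\V\rightarrow\Z$ extending $\varphi$, with $R\Phi_*\OO_\V=\OO_\Z$. The
construction commutes with base change and composition
\cite[Proposition 11.4]{KM1}.
\item[(b)]
A deformation of a model over a smooth germ is normal and $\QQ$-Gorenstein,
with canonical singularities \cite{Ka}, \cite[Chapter VI]{Nak}.
\item[(c)]
Given a divisor $D$ on $X$, there is a $D$-minimal model program over $Y$ which
terminates. On a model, a $\QQ$-Cartier divisor which is nef over $Y$ is
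semi-ample over $Y$ \cite{BCHM}, \cite[Theorem 3.24]{KM2}.
\item[(d)]
Let $\Phi:\V\rightarrow\Z$ be a locally projective crepant bimeromorphic
morphism of complex spaces with canonical singularities, and $\LB$ a line bundle
on $\V$. Then $\oplus_{m\geq0}\Phi_*\LB^m$ is locally finitely generated. This
is the analytic form of \cite{BCHM}, proven in \cite{Fu}, applied locally to
$(\V,\epsilon\D)$ with $\D\in|\LB|$ and $\epsilon$ small.
\end{enumerate}

A non-zero effective exceptional divisor is never relatively nef, by the
negativity lemma \cite[Lemma 3.39]{KM2}. Hence the classes of the prime
exceptional divisors are linearly independent. It follows also that the first
divisorial step of an $E$-minimal model program exists and contracts $E$. Thus
$E$ has a contraction.

In the situation of (a), let $F$ be a fiber of $\varphi$. The exponential
sequence identifies both the group of germs of line bundles on $V$ along $F$,
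and that on $\V$, with $H^2(F,\ZZ)$. So a line bundle $L$ on $V$ has a unique
{\em local extension} $\LB$ to $\V$, over a neighborhood of each point of $Z$.
It is relatively ample if $L$ is. Local sections of $\varphi_*L$ lift to
$\Phi_*\LB$ whenever $R^1\varphi_*L=0$. Applying the uniqueness to a multiple
of $K_\V$, we see that $\Phi$ is crepant.

\begin{lem}\label{lem-fiber}
Let $\Z\rightarrow T$ be a deformation of a model $Z$, and
$\Psi:\V\rightarrow\Z$ a locally projective crepant bimeromorphic morphism from
a normal space. Then $\V$ is flat over $T$. Its central fiber is normal, and is
bimeromorphic and crepant over $Z$.
\end{lem}

\begin{proof}
Let $t_1,\dots,t_k$ be coordinates on $T$ and $\Z_1\subset\Z$ the divisor
$t_1=0$. It has canonical singularities, by (b). So $(\Z,\Z_1)$ is purely log
terminal, by inversion of adjunction \cite[Theorem 5.50]{KM2}. An exceptional
component of $\V_1:=\Psi^*\Z_1$ would have discrepancy at most $-1$ for this
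pair. Hence $\V_1$ is the strict transform of $\Z_1$ and $(\V,\V_1)$ is purely
log terminal. Thus $\V_1$ is normal \cite[Proposition 5.51]{KM2}. These two
results follow from relative vanishing and hold for analytic germs.

$\V_1$ is a normal Cartier divisor, so adjunction shows that
$\V_1\rightarrow\Z_1$ is crepant. Repeat the argument with $t_2,\dots,t_k$.
The $t_i$ form a regular sequence on $\V$, which gives flatness.
\end{proof}

\begin{prop}\label{prop-flop}
Let $\varphi:V\rightarrow Z$ be an extremal contraction over $Y$ of a minimal
model. Let $\V$ be a deformation of $V$ over $T$, such that
$\Phi:\V\rightarrow\Z$ is small. Then there is a small modification
$\V^+\rightarrow\Z$, flat over $T$, with the following properties. The strict
transform to $\V^+$, of a local extension of a $\QQ$-divisor $D$ on $V$, is
$\QQ$-Cartier. Denote its restriction to the central fiber $V^+$ by $D^+$.
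\begin{enumerate}
\item\label{flop1}
If $\varphi$ is small, then $V^+$ is the flop of $V$ and $D^+$ is the strict
transform of $D$.
\item\label{flop2}
If $\varphi$ contracts a divisor $G$, then $V^+=V$. Furthermore, $D^+=D$ if $D$
is pulled back from $Z$, and $G^+=-aG$ for some rational number $a>0$.
\end{enumerate}
\end{prop}

Note that $\Phi$ is automatically small in case \ref{flop1}.

\begin{proof}
Choose a line bundle $L$ on $V$, such that $L^{-1}$ is $\varphi$-ample. In case
\ref{flop2} take $L=\OO_V(mG)$, with $m>0$. By (d), the relative Proj of
$\oplus_{k\geq0}\Phi_*\LB^k$ exists locally over $\Z$. It is the unique small
modification on which the strict transform $\LB^+$ of $\LB$ is $\QQ$-Cartier and
relatively ample \cite[Lemma 6.2]{KM2}. The local pieces therefore glue to a
crepant morphism $\V^+\rightarrow\Z$, and Lemma \ref{lem-fiber} applies to it.

Every $\QQ$-divisor on $V$ is $\QQ$-linearly equivalent to the sum of a multiple
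of $L$ and a pullback $\varphi^*M$. A local extension of $\varphi^*M$ is the
pullback of a local extension of $M$, and so is its strict transform. It
remains to identify $V^+$ and the relatively ample class $L^+$.

\ref{flop1}) $Z$ is terminal, so the crepant morphism $V^+\rightarrow Z$ is
small. Then $L^+$ is the strict transform of $L$, and $V^+$ is the flop.

\ref{flop2}) $G$ is the only exceptional divisor of discrepancy zero over $Z$.
The section of $L$ defining $mG$ trivializes $L^+$ over $Z\setminus\varphi(G)$.
The trivialization is meromorphic on $V^+$, since $\LB$ and $\LB^+$ have the
same sections. So $L^+$ is represented by a $\QQ$-divisor supported on the
exceptional locus.

Suppose that $G$ is not a divisor on $V^+$. Then $L^+$ is both trivial and
relatively ample, so $V^+=Z$ and $\V^+=\Z$. As $\Phi$ is small, a multiple of
$\LB$ is then pulled back from $\Z$, which is absurd. Hence $G$ is a divisor on
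$V^+$ and $L^+=cG$, where $c<0$ by the negativity lemma. Now $V$ and $V^+$ are
isomorphic in codimension one, and $-G$ is relatively ample on both. Thus
$V^+=V$.
\end{proof}

\section{The reflection of an exceptional divisor}\label{sec-reflection}
\subsection{Transport of divisor classes}\label{sec-theta}
Let $\X$ and $\X'$ be simultaneous resolutions of $\Y$. Both are smooth and
crepant over $\Y$, so they are isomorphic in codimension one. Let $D$ be a line
bundle on $X$ and $\D$ its local extension to $\X$, near the fiber over a point
of $Y$. The strict transform $\D'$ of $\D$ is a line bundle on the
corresponding open subset of $\X'$, and has the same sections as $\D$.

Choose a section which does not vanish identically on the central fiber. Let
$s$ and $s'$ be its restrictions to the copies of $X$ in $\X$ and $\X'$. The
divisor
\begin{equation}\label{eq-c}
c(D) \ := \ {\rm div}(s')-{\rm div}(s)
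\end{equation}
is $\pi$-exceptional and independent of the choices. So these local divisors
glue to an exceptional divisor on $X$. Set
\[
\theta(\X,\X')(D) \ := \ D+c(D).
\]
The divisor $c(D)$ is additive in $D$ and depends only on $c_1(D)$. We have
\[
\theta(\X',\X'')\circ\theta(\X,\X')=\theta(\X,\X''),
\]
so $\theta(\X,\X')$ is an automorphism of $\NS(X)$.

Fix a $\pi$-very ample line bundle $H$ on $X$. Then $R^i\pi_*H=0$ for $i>0$, by
Kawamata--Viehweg vanishing. Its local extensions to any deformation of $X$ are
therefore relatively generated by sections.

\begin{lem}\label{lem-theta}
The divisor $c(H)$ is effective. If $\theta(\X,\X')(H)$ is $\pi$-ample, then
$\X$ and $\X'$ are isomorphic over $\Y$. In particular, $\X'$ is determined by
$\X$ and $\theta(\X,\X')$.
\end{lem}

\begin{proof}
In (\ref{eq-c}) we may choose $s$ so that it does not vanish along any given
local branch of an exceptional divisor. This proves the first statement. Under
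the hypothesis of the second, $\X$ and $\X'$ are locally the relative Proj of
the same algebra. The resulting isomorphism is the identity on $X$, as it is a
morphism over $Y$.
\end{proof}

\subsection{The operation $\sigma_\alpha$}
Let $\alpha$ be a contraction of $E$. Apply part \ref{flop1} of Proposition
\ref{prop-flop} to each of its flops. We get a deformation $\X_1$ of $X_1$ and
morphisms
\[
\X_1 \ \stackrel{\Phi}{\longrightarrow} \ \Z \ \longrightarrow \ \Y.
\]
The spaces $\X$ and $\X_1$ are isomorphic outside closed subsets which meet
the central fibers in codimension at least two.

\begin{prop}\label{prop-reflection}
$E$ does not survive in $\X$, if and only if $\Phi$ is small. In that case
there is a simultaneous resolution $\sigma_\alpha\X$ of $\Y$ with
$\theta(\X,\sigma_\alpha\X)=s_\alpha$.
\end{prop}

\begin{proof}
An exceptional divisor of $\Phi$ meets $X_1$ along $G$, and its strict transform
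shows that $E$ survives. Conversely, if $E$ survives, then some divisor
$\G\subset\X_1$ meets $X_1$ along $G$. The central fiber of $\Phi(\G)$ is
$\varphi(G)$, which has codimension at least two in $Z$. So $\G$ is
$\Phi$-exceptional.

Assume that $\Phi$ is small. Part \ref{flop2} of Proposition \ref{prop-flop}
gives another deformation $\X_1^+$ of $X_1$. Apply part \ref{flop1} to the flops
of $\alpha$ in the reverse order. The result is a deformation $\sigma_\alpha\X$
of $X$, which blows down to $\Y$.

By Proposition \ref{prop-flop}, $\theta(\X,\sigma_\alpha\X)$ fixes the
hyperplane $C^\perp\subset\NS(X)_\QQ$ pointwise and sends $E$ to $-aE$, with
$a>0$. Its determinant is $-a$. It is an automorphism of $\NS(X)$, so $a=1$.
\end{proof}

Together with Lemma \ref{lem-theta}, this proves part \ref{A1} of Theorem
\ref{thm-A}.

Note that the bimeromorphic map $\X\dashrightarrow\sigma_\alpha\X$ is a local
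isomorphism at every point of
\begin{equation}\label{eq-U}
U \ := \ X\setminus(E\cup S),
\end{equation}
for some closed algebraic subset $S\subset X$ of codimension at least two. It
restricts to the identity on $U$.

\begin{lem}\label{lem-base-change}
Let $u:T'\rightarrow T$ be a morphism of smooth germs. If $E$ does not survive
in $u^*\X$, then it does not survive in $\X$, and
$\sigma_\alpha(u^*\X)=u^*(\sigma_\alpha\X)$.
\end{lem}

\begin{proof}
A divisor of $\X$ meeting $X$ along $E$ pulls back to such a divisor of
$u^*\X$. This proves the first statement.

Let $\Sigma\subset\X$ be the closed analytic subset where
$\X\dashrightarrow\sigma_\alpha\X$ is not a local isomorphism. It meets $X$
inside $E\cup S$. A divisorial component of $u^*\Sigma$ would meet $X$ along
$E$, so there is none. A local extension $\D$ and its strict transform agree
outside $\Sigma$. Their pullbacks thus agree outside a subset of codimension at
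least two, and are again strict transforms of one another. Hence
$\theta(u^*\X,u^*\sigma_\alpha\X)=s_\alpha$. Now use Lemma \ref{lem-theta}.
\end{proof}

\section{Comparison of two simultaneous resolutions}\label{sec-comparison}
We prove part \ref{A2} of Theorem \ref{thm-A}. Let $\X'$ be a second
simultaneous resolution of $\Y$. Write
\[
D \ := \ \theta(\X',\X)(H) \ = \ H+\sum_E c_EE.
\]
The $c_E$ are non-negative integers, by Lemma \ref{lem-theta}. We argue by
induction on $\sum c_E$.

Run a $D$-minimal model program over $Y$, until either $D$ becomes nef or the
first divisorial contraction appears. We get a sequence of flops
$X\dashrightarrow X_1$, which deforms to $\X\dashrightarrow\X_1$ by Proposition
\ref{prop-flop}. A local extension $\D$ of $D$ to $\X_1$ is the strict transform
of a relatively generated line bundle on $\X'$. So the relative base locus of a
Cartier multiple of $\D$ has codimension at least two.

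\medskip\noindent
\underline{Case 1:} $D$ is nef on $X_1$ over $Y$.
By (c), there is a morphism of models $\psi:X_1\rightarrow Z'$, such that $D$ is
the pullback of a $\QQ$-divisor $A$ which is ample over $Y$. Let
$\X_1\rightarrow\Z'$ be the blow-down. The local extension of $A$ is ample over
$\Y$ and pulls back to $\D$. So $\Z'$ and $\X'$ are locally the Proj of the same
algebra, and $\Z'=\X'$.

Hence $Z'=X$. The morphism $\psi$ is then small with smooth target, so it is an
isomorphism. It follows that $D$ is $\pi$-ample on $X$, and $\X\cong\X'$ by Lemma
\ref{lem-theta}.

\medskip\noindent
\underline{Case 2:} $X_1$ has a $D$-negative extremal divisorial contraction
$\varphi:X_1\rightarrow Z$.
This is a contraction $\alpha$ of some exceptional divisor $E$. Every curve
contracted by $\Phi:\X_1\rightarrow\Z$ is $\D$-negative, and so lies in the
relative base locus of every Cartier multiple of $\D$. Hence $\Phi$ is small.
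By Proposition \ref{prop-reflection}, $E$ does not survive in $\X$, and
\[
\theta(\X',\sigma_\alpha\X)(H) \ = \ s_\alpha(D) \ = \
D-2\,\frac{D\cdot C}{G\cdot C}\,E.
\]
Both $D\cdot C$ and $G\cdot C$ are negative. Thus replacing $\X$ by
$\sigma_\alpha\X$ decreases $c_E$ and leaves the other coefficients unchanged.
The new coefficients are again non-negative integers, by Lemma \ref{lem-theta}.
In particular, this case does not occur if $\sum c_E=0$. The induction
hypothesis completes the proof. \hfill$\Box$

\section{The Galois group}\label{sec-galois}
We prove Theorem \ref{thm-B}. Let $\X$ be the Kuranishi family of $X$.

\medskip\noindent
\underline{Step 1:} [$f$ is finite].
Let $u:\Delta\rightarrow f^{-1}(0)$ be an arc through the origin. Then
$X\times\Delta$ and $u^*\X$ are simultaneous resolutions of $Y\times\Delta$.
Every exceptional divisor survives in $X\times\Delta$. So $u^*\X$ is trivial, by
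Theorem \ref{thm-A}, and $u$ is constant. Hence the origin is isolated in its
fiber.

\medskip\noindent
\underline{Step 2:} [The group].
From now on $T:=\Def(X)$ is smooth. Let $\Gamma$ be the set of endomorphisms
$\gamma$ of the germ $T$ satisfying $f\circ\gamma=f$. The local ring of $T$ is a
domain, finite over the local ring of the reduced image of $f$. So each
$\gamma$ induces an automorphism of a fixed finite field extension. Thus
$\Gamma$ is a finite group.

For $\gamma\in\Gamma$, the families $\X$ and $\gamma^*\X$ are simultaneous
resolutions of the same deformation of $Y$. Set
$\theta_\gamma:=\theta(\X,\gamma^*\X)$. Then
\[
\theta_{\gamma\delta}=
\theta(\delta^*\X,\delta^*\gamma^*\X)\circ\theta(\X,\delta^*\X)
=\theta_\gamma\theta_\delta.
\]
If $\theta_\gamma$ acts trivially on $\NS(X)_\QQ$, then $\gamma^*\X\cong\X$, by
Lemma \ref{lem-theta}, and $\gamma=1$ by universality. So $\Gamma$ embeds in
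$GL(\NS(X)_\QQ)$.

Let $\alpha$ be a contraction of $E\in R$. The classifying map of
$\sigma_\alpha\X$ is an element of $\Gamma$ with image $s_\alpha$. Let
$W\subset\Gamma$ be the subgroup generated by these elements.

\medskip\noindent
\underline{Step 3:} [$W$ is a Weyl group].
If $\alpha$ and $\beta$ are two contractions of $E\in R$, then
$s_\alpha s_\beta$ is unipotent and of finite order. So $s_\alpha=s_\beta$.

The classes of the divisors in $R$ form a basis of a $W$-invariant subspace
$N\subset\NS(X)_\RR$. The finite group $W$ acts trivially on $\NS(X)_\RR/N$,
hence faithfully on $N$. For distinct $E,E'\in R$ we have $s_E(E')=E'+kE$. Here
$k$ is an integer, by (\ref{eq-c}). It is non-negative, since the contracted
curve $C$ may be chosen outside the strict transform of $E'$.

Choose a $W$-invariant inner product on $N$. The matrix
$\bigl(2(E',E)/(E,E)\bigr)$ is then integral, has non-positive off-diagonal
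entries, and has a positive definite symmetrization. It is thus a Cartan matrix
of finite type. This proves part \ref{B1}.

\medskip\noindent
\underline{Step 4:} [The fibers of $f$].
Let $u,v:\Delta\rightarrow T$ be arcs through the origin with
$f\circ u=f\circ v$. By Theorem \ref{thm-A}, $v^*\X$ is obtained from $u^*\X$ by
a sequence of operations $\sigma_\alpha$. By Lemma \ref{lem-base-change}, the
divisor $E$ of the first operation belongs to $R$, and
$\sigma_\alpha(u^*\X)=(s_E\circ u)^*\X$. Repeating this, we get $v=w\circ u$,
for some $w\in W$.

So every arc in the germ $T\times_{\Def(Y)}T$ lies in the finite union of the
graphs of the elements of $W$. By the curve selection lemma, the reduced fiber
product is equal to this union. Hence $T/W\rightarrow\Def(Y)$ is finite and
injective. As $T/W$ is normal, part \ref{B2} follows. \hfill$\Box$

\section{Manifolds with trivial canonical bundle}\label{sec-CY}
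We prove Theorem \ref{thm-C}. Keep the notation $\X\rightarrow T$ for the
Kuranishi family, and choose a nowhere vanishing relative $n$-form $\Omega_t$,
with $\Omega_0=\Omega$. Contraction with $\Omega$ identifies $H^1(X,T_X)$ with
$H^{n-1,1}(X)$. Fix a contraction $\alpha$ of $E$, and let
$\Phi:\X_1\rightarrow\Z$ be as in Proposition \ref{prop-reflection}. Let
$j:\widetilde{E}\rightarrow X$ be a resolution of $E$, set
$\HH:=H^0(\widetilde{E},\Omega^{n-2})$, and let
\[
j_* \ : \ \HH \ \longrightarrow \ H^{n-1,1}(X)
\]
be the Gysin homomorphism.

\subsection{Two necessary conditions}
\begin{lem}\label{lem-deep}
If $\dim B\leq n-3$, then $E$ survives in $\X$.
\end{lem}

\begin{proof}
Choose $m>0$, such that $L:=\OO_{X_1}(mG)$ is a line bundle. $X_1$ and $Z$ are
Cohen--Macaulay with trivial dualizing sheaves. By Kawamata--Viehweg vanishing,
$R\varphi_*L^{-1}$ is an ideal sheaf $J$, and $\OO_Z/J$ is supported on $B$.
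Duality gives
\[
R^1\varphi_*L \ \cong \ {\mathcal Ext}^1(J,\OO_Z) \ \cong \
{\mathcal Ext}^2(\OO_Z/J,\OO_Z) \ = \ 0.
\]
So the section defining $mG$ lifts to a local extension of $L$. The zero divisor
of the lift meets $X_1$ along $G$, and is therefore $\Phi$-exceptional. Now use
Proposition \ref{prop-reflection}.
\end{proof}

For $E\in R$, denote by $\tau$ the action of $s_E$ on $H^1(X,T_X)$. It is a
non-trivial involution, since the finite group $W$ acts faithfully on the smooth
germ $T$.

\begin{lem}\label{lem-gysin}
If $E\in R$, then $(\xi-\tau\xi)\contr\Omega$ belongs to $j_*\HH$, for all
$\xi\in H^1(X,T_X)$.
\end{lem}

\begin{proof}
The form $\Omega_t$ induces a relative $n$-form $\Omega'_t$ on
$\sigma_\alpha\X$, with $\Omega'_0=\Omega$. The two families are isomorphic near
the set $U$ of (\ref{eq-U}). So $\Omega_t$ and $\Omega'_t$ have the same periods
over the parallel transport of every compact $n$-cycle in $U$.

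Hence the derivative of $[\Omega_t]-[\Omega'_t]$ in the direction $\xi$ lies in
the kernel of $H^n(X,\CC)\rightarrow H^n(U,\CC)$. Its component of type
$(n-1,1)$ is $(\xi-\tau\xi)\contr\Omega$. The kernel is the sum of the Gysin
images of resolutions of $E$ and of the components of $S$
\cite[Corollaire 8.2.8]{De}. The latter contribute only types $(p,q)$ with
$p,q\geq2$.
\end{proof}

\subsection{Periods of transversal slices}
We may now assume that $\dim B=n-2$. Near a general point of $B$, the variety
$Z$ is the product of a rational double point and a polydisc $P$ with
coordinates $z=(z_1,\dots,z_{n-2})$. Its inverse image $V\subset X_1$ is the
product of the minimal resolution and $P$. As $G$ is irreducible, the monodromy
permutes the exceptional curves $\ell_i$ transitively. So the singularity is of
type $A_1$ or $A_2$.

Set $G_i:=\ell_i\times P$ and $\ell:=\sum\ell_i$. Up to the sign of the form,
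$\Lambda:=H^2(V,\ZZ)$ is the weight lattice, the $G_i$ are the simple roots, and
$G=\sum G_i$ is a root. We have $G\cdot\ell=-2$.

$\widetilde{E}$ is generically a $\PP^1$-fibration over a cover of $B$ of degree
one or two, and every $\eta\in\HH$ is pulled back from this cover. Thus the
restriction of $\eta$ to $G_i$ is the pullback of a form $\eta_i$ on $P$. Let
$\HH^+\subset\HH$ be the subspace where $\eta_i$ is independent of $i$. It
consists of the forms pulled back from a resolution of $B$, so
$\dim\HH^+=g(\alpha)$.

Lift the coordinates $z$ to $\Z$ and choose a small Milnor neighborhood there.
Its inverse image $\V\subset\X_1$ is a smooth and topologically trivial family
of surfaces over $P\times T$. Write $\Omega_t=\omega_{z,t}\wedge dz$, where
$dz:=dz_1\wedge\dots\wedge dz_{n-2}$. The class
$[\omega_{z,t}]\in\Lambda\otimes\CC$ vanishes at $t=0$, since the $\ell_i$ are
holomorphic curves. For $\xi\in H^1(X,T_X)$, set
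\[
\beta(\xi) \ := \ \partial_\xi[\omega_{z,t}]\otimes dz
\ \ \in \ \ \Lambda\otimes H^0(P,\Omega^{n-2}_P).
\]

\begin{lem}\label{lem-beta}
There is a constant $\kappa\neq0$, such that
$\beta(\xi)=\kappa\sum_i[G_i]\otimes\eta_i$, whenever
$\xi\contr\Omega=j_*\eta$.
\end{lem}

\begin{proof}
Let $\xi_V\in H^1(V,T_V)$ be the Kodaira--Spencer class of $\V$ in the direction
$\xi$. Trivialize $\V$ smoothly, compatibly with the map to $P$. The derivative
of $\Omega_t$ has components of types $(n,0)$ and $(n-1,1)$, and the second
represents $\xi_V\contr\Omega$. So $\beta(\xi)\cdot\ell_k$ is the integral of
$\xi_V\contr\Omega$ along the fibers of $G_k\rightarrow P$.

$\X$ and $\X_1$ agree outside a subset which meets $V$ in codimension at least
two. Restriction to the complement of such a subset is injective on
$H^1(V,\Omega^{n-1}_V)$. Hence $\xi_V\contr\Omega$ is the sum of the Gysin images
of the forms $\eta_i$ on the $G_i$. Up to a non-zero constant, this sum is
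$\sum_i c_1(\OO_V(G_i))\wedge\eta_i$. Its fiber integral over $G_k$ is
$\sum_i(G_i\cdot\ell_k)\eta_i$.
\end{proof}

\begin{lem}\label{lem-equivariance}
If $E\in R$, then $\beta(\tau\xi)=r\beta(\xi)$, where $r$ is the reflection of
$\Lambda$ in the root $G$.
\end{lem}

\begin{proof}
Let $\V^+\subset\X_1^+$ be the inverse image of the same neighborhood in $\Z$.
Both $\V$ and $\V^+$ are smooth. So the construction of section \ref{sec-theta}
gives an automorphism $\theta_V$ of $\Lambda$. It acts trivially modulo the root
lattice, by (\ref{eq-c}), and $\theta_V(G)=-G$.

The exceptional loci of $\V$ and $\V^+$ over $\Z$ have codimension at least two
and are unions of compact curves in the slices. So they do not dominate
$P\times T$, and the slices of $\V$ and $\V^+$ over a general point $(z,t)$ are
isomorphic. The isomorphism matches each line bundle with its strict transform,
and so acts on $\Lambda$ by $\theta_V$. Hence $\theta_V$ is an isometry, and it
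carries the period $[\omega_{z,t}]$ of $\V$ to that of $\V^+$.

An isometry of the lattice $A_1$ or $A_2$, which is trivial on the discriminant
group, belongs to the Weyl group. The only element of that group sending $G$ to
$-G$ is $r$. Finally, the family $\X_1^+$ corresponds to
$\sigma_\alpha\X=s_E^*\X$. Differentiate the equality of periods at $t=0$.
Rescaling the relative $n$-form by a function equal to $1$ at $t=0$ does not
affect the derivative.
\end{proof}

\subsection{Proof of Theorem \ref{thm-C}}
The case $\dim B\leq n-3$ is Lemma \ref{lem-deep}. Let $\dim B=n-2$.

Suppose that $E$ survives. Then every slice of $\V$ contains a compact
holomorphic curve whose class is a positive multiple of $\ell$. So
$\beta(\xi)\cdot\ell=0$, for all $\xi$. If $\eta\in\HH^+$ and
$\xi\contr\Omega=j_*\eta$, then $\beta(\xi)\cdot\ell=-2\kappa\eta_1$, by Lemma
\ref{lem-beta}. Hence $\HH^+=0$ and $g(\alpha)=0$.

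Suppose that $E\in R$. Let $\xi$ satisfy $\tau\xi=-\xi$. Then
$\xi\contr\Omega=j_*\eta$ for some $\eta\in\HH$, by Lemma \ref{lem-gysin}. By
Lemma \ref{lem-equivariance}, $\beta(\xi)$ lies in the $(-1)$-eigenspace of $r$,
which is spanned by $G$. So $\eta\in\HH^+$, by Lemma \ref{lem-beta}.

Conversely, let $\xi\contr\Omega=j_*\eta$, with $\eta\in\HH^+$, and decompose
$\xi=\xi_++\xi_-$ into eigenvectors of $\tau$. We have just shown that
$\xi_-\contr\Omega=j_*\eta'$, with $\eta'\in\HH^+$. Then
\[
\beta(\xi_+) \ = \ \kappa\,[G]\otimes(\eta_1-\eta'_1).
\]
The left hand side is fixed by $r$, and the right hand side changes sign under
$r$. So $\eta=\eta'$ and $\xi=\xi_-$.

The $(-1)$-eigenspace of $\tau$ is thus $j_*\HH^+$. The map $j_*$ is injective
on $\HH^+$, by Lemma \ref{lem-beta}, so this eigenspace has dimension
$g(\alpha)$. As $\tau\neq1$, we get $g(\alpha)>0$. \hfill$\Box$

\end{document}
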